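\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sch}{\mathfrak{S}}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[Generic loss of derivatives]{Generic loss of derivatives in two-dimensional ideal fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

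\begin{abstract}
A generic solution of the Euler equation on the two-dimensional torus
is shown to lose two thirds of its derivatives in infinite time. For a
residual and prevalent set of initial vorticities in $C^k$, the
$C^s$-norm of the solution is unbounded for every $s>k/3$, $s\geq 3$.
Parallel results hold in the Sobolev and Gevrey scales. Generic growth
on the torus was previously known only in the norm of the data. The
proof follows shortwave perturbations of frequency $M$ in the nonlinear
equation up to time $M^{2-\e}$, with no stability assumption on the
underlying flow.
\end{abstract}

\keywords{ideal fluid, Yudovich's conjecture, loss of smoothness,
shortwave perturbations, $\e$-entropy, Schatten class, Reeb graph,
prevalence}

\maketitle

\tableofcontents

\section{Introduction}

The problem studied here goes back to Yudovich's work
\cite{Yu74,Yu00} on the slow deterioration of two-dimensional ideal
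flows. The vorticity of such a flow on the torus
$\T^2=\R^2/2\pi\Z^2$ obeys the Euler equation
\begin{equation}\label{euler}
 \p_t\w+u\cdot\n\w=0,\qquad u=\n^\perp\Delta^{-1}\w .
\end{equation}
Smooth data stay smooth, but the bounds on derivatives are not uniform
in time. Yudovich conjectured that the derivatives do grow without
bound for a substantial set of flows (see \cite{MSY} and the survey
\cite{DE}).

Growth has been found in many particular situations. Nadirashvili
\cite{Na} exhibited it near shear flows in a domain with boundary, and
Drivas, Elgindi and Jeong \cite{DEJ} near general stable steady states
with differential rotation. Faster than linear rates were obtained on
the torus by Denisov \cite{De} and Zlato\v{s} \cite{Zl}, and double
exponential rates by Kiselev and \v{S}ver\'ak \cite{KS} in the disc and
by Chen and Zhang \cite{CZ} in the plane. A result covering the entire
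phase space on the torus was proved recently by Alazard and Said
\cite{AS}. It states that for every $k>1$ one has
\begin{equation}\label{ASresult}
 \sup_{t\geq0}\|\w(t)\|_{H^k}=\infty
 \quad\text{for all $\w_0$ in a dense $G_\delta$ subset of $H^k$},
\end{equation}
and similarly for $C^1$ and $W^{1,p}$, $p>2$.

In \eqref{ASresult} the growing norm is the norm of the data. So it
remains possible that a generic $H^k$-solution is bounded in $H^s$ for
every $s<k$, that is, that no positive amount of smoothness is lost.
This restriction comes from the method, which originates with Koch
\cite{Ko}. One fixes a time at which the flow map has a large
derivative, adds a perturbation of frequency $M$, and lets
$M\to\infty$. The frequency is multiplied by a large constant, and a
perturbation that is small in $H^k$ remains invisible in $H^s$. To
affect a weaker norm the frequency has to be multiplied by a power of
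$M$. In a flow that merely shears, this takes a time that is a power of
$M$, whereas nearby solutions may separate in a time of order $\log M$.

In this paper we answer the question left open by \eqref{ASresult}: a
definite portion of smoothness is lost, and it is at least two thirds.
All spaces below consist of real functions on $\T^2$ with zero mean. For
noninteger $k$, $C^k$ is the H\"older space.

\begin{theorem}\label{T:main}
Let $\cX$ be either $C^k$ with $k\geq3$, or $H^k$ with $k>4$, and let
$\kappa=\max\{k,6\}$. For all $\w_0$ in a prevalent dense $G_\delta$
subset of $\cX$ the solution of \eqref{euler} has the following
properties:
\begin{itemize}
 \item[1)] $\sup_{t\geq0}\|\w(t)\|_{C^s}=\infty$ whenever $s>k/3$ and
 $s\geq3$;
 \item[2)] $\sup_{t\geq0}\|\w(t)\|_{H^s}=\infty$ whenever $s>k/3$ and
 $s>4$;
 \item[3)] if $\sup_{t\geq0}\|\w(t)\|_{C^3}<\infty$, then
 $$
 \limsup_{t\to\infty}t^{-\beta}\|\w(t)\|_{H^s}=\infty
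 \quad\text{whenever }0\leq2\beta<3s-\kappa .
 $$
\end{itemize}
\end{theorem}

For instance, a generic vorticity of class $C^8$ develops unbounded
third derivatives. For $s=k\geq6$, part 3) allows any $\beta<k$; note
that $t^k$ is the rate of a passive scalar in a steady shear.
Prevalence, the infinite-dimensional substitute for full measure, is
recalled in Section \ref{S:form}.

The factor three also appears for infinitely smooth data. For
$\sigma\geq1$ and $r>0$ let $G^{\sigma,r}$ be the Gevrey space with norm
$\|\exp(r\Lambda^{1/\sigma})f\|_{L^2}$, where
$\Lambda=(-\Delta)^{1/2}$.

\begin{theorem}\label{T:gevrey}
For all $\w_0$ in a prevalent dense $G_\delta$ subset of $G^{\sigma,r}$
one has $\sup_{t\geq0}\|\w(t)\|_{G^{\sigma',r'}}=\infty$ for every
$1\leq\sigma'<3\sigma$ and every $r'>0$.
\end{theorem}

Thus a generic analytic flow has no uniform bound in any complex strip,
or even in any Gevrey class of index less than three.

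Both theorems are deduced in Section \ref{S:growth} from a finite-time
statement, Theorem \ref{T:transfer}. It says that all but an
exponentially small fraction of small perturbations of frequency $M$
reach frequency $M^{3-\e}$ by the time $T=M^{2-\e}$, unless the
vorticity leaves a fixed class of Morse functions. We do not construct
approximate solutions. In Section \ref{S:entropy} we show instead that
the perturbed solutions can be sorted into $\exp(CT^{p})$ groups, with
$p$ close to $1$, so that solutions of one group stay close up to time
$T$. The perturbations form a space of dimension of order $M^2$, so some
group is large. The difference of two of its members behaves, in the one
respect that we need, like a passive scalar. The shear that acts on this
difference is supplied by Section \ref{S:twist}, where we prove that the
flow twists the level curves of its own vorticity at a linear rate.

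Several ingredients are borrowed. The source of the twist is a variant
of the rotation virial identity of Alazard and Said \cite{AS}. Baire's
theorem is used as in \cite{AS} and in Hani \cite{Ha}. Comparison of
$\e$-entropies is a method of Kolmogorov and Vitushkin, which Shirikyan
\cite{Sh} applied to a control problem for the Euler equation. Covering
sets of trajectories in a space-time norm is familiar from the theory of
attractors \cite{MP}, and differentiation along transported vector
fields from the theory of vortex patches \cite{Ch}.

Our results fall short of the strongest form of Yudovich's conjecture.
We do not prove that one fixed norm, such as $\|\n\w\|_{L^\infty}$, is
unbounded for generic data in $C^\infty$, and we do not claim that the
fraction $1/3$ is optimal (see Remark \ref{R:limit}).

\section{Formulation}\label{S:form}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product
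of $L^2$, and put $\|f\|_{H^s}=\|\Lambda^sf\|$. The Fourier projection
onto $|\xi|>N$ is denoted by $P_{>N}$. We use
$\n^\perp=(-\p_2,\p_1)$ and $\nu^\perp=(-\nu_2,\nu_1)$. Most of our
solutions are bounded in $C^3$ by a number $K\geq1$. Positive constants
$C$ and $c$ may depend on $K$ and on fixed exponents. Any other
dependence is indicated.

\subsection{Solutions and their differences}
By the classical H\"older theory (see \cite{Ch}), a datum
$\w_0\in C^{2,\alpha}$, $0<\alpha<1$, gives rise to a unique global
solution of \eqref{euler}, whose velocity is bounded in $C^{3,\alpha}$
on bounded time intervals, uniformly for bounded sets of data. Let
$\f_t$ be the flow of $u$. It preserves area, and
$\w(t)=\w_0\circ\f_t^{-1}$. Hence $\w\in C(\R;C^3)$ if $\w_0\in C^3$.
We consider only such solutions. Note that
$\|u\|_{C^3}\leq C\|\w\|_{C^3}$.

A family of vector fields $F_t$ is {\bf transported} by a solution if
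$F_t\circ\f_t=D\f_t\,F_0$. The field $\n^\perp\w(t)$ is an example.

For a divergence-free field $X$ let $A_Xf=X\cdot\n\Delta^{-1}f$. The
difference $d=\tilde\w-\w$ of two solutions satisfies the exact equation
\begin{equation}\label{diff}
 \p_td+u\cdot\n d=A_{\tilde X}d,\qquad \tilde X=\n^\perp\tilde\w .
\end{equation}
With $\psi=\Delta^{-1}f$, integration by parts gives
\begin{equation}\label{sym}
 |(A_Xf,f)|=\Big|\int (DX\,\n\psi)\cdot\n\psi\,dx\Big|
 \leq C\|X\|_{C^1}\|\Lambda^{-1}f\|^2 .
\end{equation}
So, as long as $\|\tilde\w\|_{C^3}\leq K$,
\begin{equation}\label{energy}
 \Big|\frac{d}{dt}\|d\|^2\Big|\leq C\|\Lambda^{-1}d\|^2\leq C\|d\|^2 .
\end{equation}
By \eqref{energy} and interpolation, convergence of data in $C^3$
implies convergence of the velocities, and then of the maps
$\f_t^{\pm1}$, in $C^3$. Therefore $\w_0\mapsto\w(t)$ is continuous in
$C^3$ for each $t$.

\subsection{Morse vorticities}
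We call $f\in C^3$ {\bf simple} if its critical points are nondegenerate
and have pairwise distinct values. Let $\cM_K$ be the set of $f\in C^3$
such that
\begin{itemize}
 \item[(M1)] $\|f\|_{C^3}\leq K$;
 \item[(M2)] $|\n f|+|\det D^2f|\geq1/K$ on $\T^2$;
 \item[(M3)] $|f(z)-f(z')|\geq1/K$ for any distinct critical points
 $z,z'$.
\end{itemize}
Nondegenerate critical points persist under perturbation, so $\cM_K$ is
closed in $C^3$. The union of all $\cM_K$ is the set of simple
functions, which is open.

\begin{lemma}\label{L:morse}
If $\w_0$ is simple and $\sup_{t\geq0}\|\w(t)\|_{C^3}<\infty$, then
there is a $K$ such that $\w(t)\in\cM_K$ for all $t\geq0$.
\end{lemma}

\begin{proof}
The map $\f_t$ carries the critical points of $\w_0$ to those of $\w(t)$
and preserves their values, so only (M2) is in question. By the Morse
lemma there is a constant $C_0$ such that the set $\{|\w_0-h|<\eta\}$
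has area at most $C_0\eta|\log\eta|$ for all $h\in\R$ and $\eta<1/2$.
The same is true of $\w(t)$, and of any uniform limit of these
functions.

If (M2) fails for every $K$, then some sequence $\w(t_j)$ converges in
$C^2$ to a function $f\in C^{2,1}$ with a degenerate critical point. In
suitable orthogonal coordinates centered at this point,
$|f(x)-f(0)|\leq C(x_1^2+|x|^3)$. Hence $\{|f-f(0)|<\eta\}$ contains a
rectangle with sides $c\eta^{1/2}$ and $c\eta^{1/3}$. For small $\eta$
this contradicts the bound on the area.
\end{proof}

\subsection{Typical properties}
A Borel subset $\cE$ of a Banach space $\cX$ is {\bf shy} if some
compactly supported Borel probability measure vanishes on every
translate of $\cE$. The complement of a shy set is {\bf prevalent}. Shy
sets have empty interior, and a countable union of shy sets is shy
\cite{HSY}. We say that a property is {\bf typical} in $\cX$ if it holds
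outside a countable union of closed shy sets. By Baire's theorem, a
typical property holds on a prevalent dense $G_\delta$ set.

\begin{lemma}\label{L:simple}
Suppose $\cX$ embeds continuously in $C^3$ and contains the
trigonometric polynomials with zero mean. Then being simple is typical
in $\cX$.
\end{lemma}

\begin{proof}
The nonsimple functions form a closed set. Embed $\T^2$ in $\R^4$ as a
product of circles, and let $\mathcal P$ be the space of restrictions of
polynomials of degree at most three, with their means subtracted. For
$x\neq y$ the map
$$
 g\mapsto J(g;x,y)=(\n g(x),\n g(y),g(x)-g(y))
$$
takes $\mathcal P$ onto $\R^5$. Let $f\in\cX$. By the parametric
transversality theorem, for almost every $g\in\mathcal P$ zero is a
regular value of both $x\mapsto\n(f+g)(x)$ and
$(x,y)\mapsto J(f+g;x,y)$, $x\neq y$. The second map has a
four-dimensional domain and so omits zero. Thus $f+g$ is simple, and the
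normalized Lebesgue measure on a ball in $\mathcal P$ has the required
property.
\end{proof}

\section{Transfer to high frequencies}\label{S:transfer}

Let $V_M$ be the space of real trigonometric polynomials with
frequencies in $M\leq|\xi|\leq2M$. Its dimension $n=n(M)$ is comparable
to $M^2$. Let $B_M(a)$ be the closed $L^2$-ball of radius $a$ in $V_M$,
and $\mu_{M,a}$ the normalized Lebesgue measure on it.

\begin{theorem}\label{T:transfer}
For any $K\geq1$ and $0<\e<1$ there are $\delta>0$ and $M_0$ with the
following property. Let $\w_*\in C^3$ be arbitrary, and let
$$
 M\geq M_0,\qquad 0<a\leq M^{-6},\qquad T=M^{2-\e},\qquad N=\delta MT .
$$
Let $E$ be the set of those $v\in B_M(a)$ for which the solution with
datum $\w_*+v$ satisfies
\begin{equation}\label{quiet}
 \w(t)\in\cM_K\ \text{ for }0\leq t\leq T,\qquad
 \|\n P_{>N}\w(T)\|\leq Na .
\end{equation}
Then $\mu_{M,a}(E)\leq e^{-n}$.
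\end{theorem}

The theorem rests on three propositions. The first one bounds the number
of ways in which close solutions can separate. By the diameter of a set
of solutions at time $t$ we mean the $L^2$-diameter of the set of their
values at $t$.

\begin{proposition}\label{P:entropy}
For any $K\geq1$ and $p>1$ there are $C_*,c_*>0$ with the following
property. Let $\cS$ be a set of solutions bounded in $C^3$ by $K$ on an
interval $[t_0,t_0+\ell]$. Suppose that the diameter of $\cS$ at $t_0$
is at most $\rho$, where $0<\rho\leq c_*\ell^{-3}$. Then $\cS$ is a
union of at most $\exp(C_*\ell^p)$ subsets, each of which has diameter
at most $2\rho$ at all times in $[t_0,t_0+\ell]$.
\end{proposition}

The second one provides a direction that the flow compresses by a factor
of order $T$.

\begin{proposition}\label{P:twist}
For any $K\geq1$ there is a $T_0$ with the following property. If
$T\geq T_0$ and $\w(t)\in\cM_K$ for $0\leq t\leq T$, then $\w$
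transports a family of $C^1$ vector fields $F_t$ such that
\begin{equation}\label{field}
 \sup_{0\leq t\leq T}\|F_t\|_{C^1}\leq C,\qquad \|F_0\|\geq c,\qquad
 \|F_T\|_{L^\infty}\leq C/T .
\end{equation}
\end{proposition}

If $d$ were a passive scalar, $\|F_t\cdot\n d\|$ would be constant.
According to the third proposition, the error caused by the right hand
side of \eqref{diff} involves no derivatives of $d$.

\begin{proposition}\label{P:passive}
Let $\w$ and $\tilde\w$ be solutions bounded in $C^3$ by $K$ on $[0,T]$,
let $d=\tilde\w-\w$, and let the $C^1$ fields $F_t$ be transported by
$\w$. Then on $[0,T]$
\begin{equation}\label{passive}
 \Big|\frac{d}{dt}\|F_t\cdot\n d\|^2\Big|
 \leq C\|F_t\|_{C^1}^2\|d\|^2 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:transfer}]
The set $E$ is closed. Suppose $\mu_{M,a}(E)>e^{-n}$. Choose $p>1$ with
$p(2-\e)<2$. For large $M$ we have $2a\leq c_*T^{-3}$ and
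$C_*T^p\leq n$. We apply Proposition \ref{P:entropy} on $[0,T]$, with
$\rho=2a$, to the solutions issuing from $\w_*+E$. It yields a subset
$E'\subset E$ of outer measure greater than $e^{-2n}$ whose solutions
stay within $4a$ of each other on $[0,T]$.

Fix $v_0\in E'$, let $\w$ be the corresponding solution, and take $F_t$
from Proposition \ref{P:twist}. For any $v\in E'$, with solution
$\tilde\w$, the difference $d=\tilde\w-\w$ satisfies $\|d(t)\|\leq4a$.
Splitting $d(T)$ at frequency $N$ and using \eqref{quiet}, we get
$$
 \|\n d(T)\|\leq4Na+2Na=6\delta MTa .
$$
So $\|F_T\cdot\n d(T)\|\leq C\delta Ma$, and by \eqref{passive}
$$
 \|F_0\cdot\n(v-v_0)\|^2\leq C\delta^2M^2a^2+CTa^2 .
$$
Consider the quadratic form $Q(v)=M^{-2}\|F_0\cdot\n v\|^2$ on $V_M$. If
$M$ is so large that $M^{-\e}\leq\delta^2$, we have shown that
\begin{equation}\label{thin}
 Q(v-v_0)\leq C\delta^2a^2,\qquad v\in E' .
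\end{equation}

The eigenvalues of $Q$ lie in an interval $[0,C_1]$. Computing the trace
in the basis of sines and cosines, and using the symmetry
$\xi\mapsto\xi^\perp$ of the set of frequencies, we find
$$
 \tr Q=\frac1{4\pi^2M^2}\sum_\xi\int(F_0\cdot\xi)^2dx
 =\frac{\|F_0\|^2}{8\pi^2M^2}\sum_\xi|\xi|^2\geq c_1n .
$$
Hence the number $m$ of eigenvalues that are at least $c_1/2$ satisfies
$m\geq c_2n$, where $c_2=c_1/(2C_1)$. Let $\Pi$ be the orthogonal
projection onto the span of the corresponding eigenvectors. By
\eqref{thin}, $\|\Pi(v-v_0)\|\leq C_2\delta a$ on $E'$. Thus $E'$ lies in
the product of an $m$-dimensional ball of radius $C_2\delta a$ and an
$(n-m)$-dimensional ball of radius $a$. A product of two balls of radius
$a$ fits in a ball of radius $\sqrt2a$. So the outer measure of $E'$ is
at most $(C_2\delta)^m2^{n/2}$.

The constants $C_2$ and $c_2$ depend only on $K$. Choosing $\delta$ so
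that $\sqrt2(C_2\delta)^{c_2}\leq e^{-2}$, we arrive at a contradiction.
\end{proof}

We prove Proposition \ref{P:passive} now. The other two propositions
occupy Sections \ref{S:entropy} and \ref{S:twist}.

\begin{proof}[Proof of Proposition \ref{P:passive}]
We have $(F_t\cdot\n d)\circ\f_t=F_0\cdot\n(d\circ\f_t)$ and, by
\eqref{diff}, $\p_t(d\circ\f_t)=(A_{\tilde X}d)\circ\f_t$. Put
$\psi=\Delta^{-1}d\in C^4$. Since $\f_t$ preserves area, we obtain, with
summation over repeated indices,
\begin{align*}
 \frac12\frac{d}{dt}\|F\cdot\n d\|^2
 &=\int F^iF^j\,\p_i\Delta\psi\;\p_j(\tilde X^l\p_l\psi)\,dx\\
 &=-\int F^iF^j\tilde X^l\,\p_{mm}\psi\;\p_{ijl}\psi\,dx
 +O\big(\|F\|_{C^1}^2\|\tilde X\|_{C^2}\|d\|^2\big).
\end{align*}
Fix the indices, let $b=F^iF^j\tilde X^l$, and write
$[\alpha|\alpha']=\int b\,\p_\alpha\psi\,\p_{\alpha'}\psi\,dx$. Moving
one derivative from a factor of order three to a factor of order two
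changes the sign and produces an error $O(\|b\|_{C^1}\|d\|^2)$. Modulo
such errors,
$$
 [mm|ijl]\equiv-[mmi|jl]\equiv[mi|jlm]\equiv-[mij|lm]
 \equiv[ij|lmm]\equiv-[ijl|mm].
$$
The last term is $-[mm|ijl]$. Hence
$[mm|ijl]=O(\|b\|_{C^1}\|d\|^2)$, and \eqref{passive} follows.
\end{proof}

\begin{remark}\label{R:limit}
The condition $T\ll M^2$ was used twice: to make the error in
\eqref{passive} small, and to make $T^p$ smaller than $\dim V_M$.
Heuristically, $M^2$ is the time that the operator $A_{\tilde X}$ of
order $-1$ needs to move a packet of frequency $M$ by a unit distance
relative to the fluid. After that time the packet may have left the
region in which the flow twists. This is the origin of the factor three
in our theorems.
\end{remark}

\section{Local entropy}\label{S:entropy}

In this section we prove Proposition \ref{P:entropy}. By \eqref{energy}
there is an $\ell_0=\ell_0(K)>0$ such that for $\ell\leq\ell_0$ no
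subdivision of $\cS$ is needed. For longer intervals we first treat
solutions that are already known to stay close.

\begin{lemma}\label{L:improve}
There are $C_1,c_*>0$, depending on $K$ and $p$, with the following
property. Let $\cS$ and $\rho\leq c_*\ell^{-3}$ be as in Proposition
\ref{P:entropy}. Suppose in addition that $\ell\geq\ell_0$ and that the
diameter of $\cS$ is at most $4\rho$ at all times in $[t_0,t_0+\ell]$.
Then $\cS$ is a union of at most $\exp(C_1\ell^p)$ subsets of diameter
at most $2\rho$ at all these times.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:entropy}]
Let $C_*=C_1/(1-2^{1-p})$. We use induction on the least $j\geq0$ with
$\ell\leq2^j\ell_0$. The case $j=0$ has been noted. For $j\geq1$ we apply
the induction hypothesis to $\cS$ on the first half of the interval. We
then apply it to each of the resulting subsets on the second half, with
$2\rho$ in place of $\rho$. This is allowed because
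$2\rho\leq c_*(\ell/2)^{-3}$. We obtain subsets of diameter at most
$4\rho$ on the whole interval, and subdivide each of them by Lemma
\ref{L:improve}. The logarithm of the total number of subsets is at most
$2C_*(\ell/2)^p+C_1\ell^p=C_*\ell^p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:improve}]
We may assume $t_0=0$. Let $\cH=L^2([0,\ell];L^2)$, and fix $q$ with
$1<q<p$.

{\sc Step 1.} \emph{An integral equation.}

Fix one solution $\w\in\cS$ and put $X=\n^\perp\w$. For
$\tilde\w\in\cS$ the difference $w=\tilde\w-\w$ satisfies, by
\eqref{diff},
$$
 \p_tw+u\cdot\n w=A_Xw+g,\qquad g=\n^\perp w\cdot\n\Delta^{-1}w .
$$
The Gagliardo--Nirenberg inequality
$\|\n w\|_{L^\infty}\leq C\|w\|^{1/2}\|w\|_{C^3}^{1/2}$ gives
$\|g\|\leq C\rho^{3/2}$. In view of \eqref{sym} we can write
$$
 A_{X(t)}=S(t)+\Lambda^{-1}B(t)\Lambda^{-1},
$$
where $S(t)$ is skew-adjoint, $B(t)$ is self-adjoint, and both are norm
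continuous in $t$ and bounded by $C$. The equation
$\p_tf+u\cdot\n f=Sf$ has a strongly continuous unitary solution
operator $W(t):f(0)\mapsto f(t)$. Indeed, $f\circ\f_t$ solves an ordinary
differential equation in $L^2$ with a bounded, strongly continuous,
skew-adjoint coefficient.

Let $G(t)=\Lambda^{-1}W(t)$. Define $\Gamma:L^2\to\cH$ and
$\cV:\cH\to\cH$ by
$$
 (\Gamma f)(t)=G(t)f,\qquad (\cV y)(t)=\int_0^tG(t)G(t')^*y(t')\,dt' ,
$$
and let $B$ act on $\cH$ pointwise in time. By Duhamel's formula,
$y=\Lambda^{-1}w$ satisfies
\begin{equation}\label{volterra}
 y=\Gamma w(0)+\cV By+\mathcal R,\qquad
 \|\mathcal R\|_{\cH}\leq C\ell^{3/2}\rho^{3/2}\leq C\sqrt{c_*}\,\rho .
\end{equation}

{\sc Step 2.} \emph{Singular values.}

Let $\|\cdot\|_{\Sch_q}$ denote the Schatten norm, i.e. the
$\ell^q$-norm of the sequence of singular values. We claim that
\begin{equation}\label{schatten}
 \|\Gamma\|_{\Sch_{2q}}^2\leq C\ell,\qquad \|\cV\|_{\Sch_q}\leq C\ell .
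\end{equation}
For an interval $I\subset[0,\ell]$ let $\Gamma_I=1_I\Gamma$. Then
$\Gamma_I^*\Gamma_I=\int_IW(t)^*\Lambda^{-2}W(t)\,dt$. The operator
$\Lambda^{-2}$ belongs to $\Sch_q$, because
$\sum_{\xi\neq0}|\xi|^{-2q}<\infty$. Since $W(t)$ is unitary,
$\|\Gamma_I\|_{\Sch_{2q}}^2\leq C|I|$. This includes the first bound in
\eqref{schatten}.

The second is an instance of Matsaev's theorem on triangular truncation
\cite{GK}. We give a direct proof by a dyadic decomposition, as in
\cite{CK}. Let $I^-$ and $I^+$ be the left and right halves of $I$. Up to
a null set, the triangle $\{t>t'\}$ is the disjoint union of the squares
$I^+\times I^-$ over all dyadic subintervals $I$ of $[0,\ell]$. Therefore
$$
 \cV=\sum_{j\geq0}\cV_j,\qquad
 \cV_j=\sum_{|I|=2^{-j}\ell}\Gamma_{I^+}\Gamma_{I^-}^* ,
$$
with convergence in the operator norm. The $2^j$ terms of $\cV_j$ act in
the mutually orthogonal subspaces $L^2(I;L^2)$. By H\"older's inequality
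each has $\Sch_q$-norm at most $C2^{-j}\ell$. So
$\|\cV_j\|_{\Sch_q}\leq C2^{j/q-j}\ell$, and summation over $j$ proves
\eqref{schatten}.

{\sc Step 3.} \emph{The covering.}

Let $\eta>0$. By \eqref{schatten}, at most $C(\eta)\ell^q$ singular
values of $\Gamma$ exceed $\eta$, and at most $C\ell^q$ singular values
of $\cV B$ exceed $1/2$. Hence there is an orthogonal projection $\Pi$ in
$\cH$ of rank $R\leq C(\eta)\ell^q$ such that, in the operator norm,
$$
 \|(1-\Pi)\Gamma\|\leq\eta,\qquad \|(1-\Pi)\cV B\|\leq1/2 .
$$
Let $y_1,y_2$ correspond to $\w_1,\w_2\in\cS$. Subtracting the two
equations \eqref{volterra} and applying $1-\Pi$, we obtain
$$
 \|y_1-y_2\|_{\cH}\leq\|\Pi(y_1-y_2)\|_{\cH}+\eta\rho
 +\tfrac12\|y_1-y_2\|_{\cH}+C\sqrt{c_*}\,\rho .
$$
All the vectors $\Pi y$ lie in an $R$-dimensional ball of radius
$4\rho\sqrt\ell$. We cover it by at most $(1+8\sqrt\ell/\eta)^R$ balls of
radius $\eta\rho$, and subdivide $\cS$ accordingly. If $\w_1,\w_2$ belong
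to the same subset, then
$\|y_1-y_2\|_{\cH}\leq C(\eta+\sqrt{c_*})\rho$. Since
$y_1-y_2=\Lambda^{-1}(\w_1-\w_2)$, the first inequality in
\eqref{energy} yields
$$
 \|\w_1(t)-\w_2(t)\|^2\leq\rho^2+C(\eta+\sqrt{c_*})^2\rho^2,
 \qquad 0\leq t\leq\ell .
$$
This is at most $4\rho^2$ if $\eta$ and $c_*$ are small in terms of $K$.
Finally, $R\log(1+8\sqrt\ell/\eta)\leq C_1\ell^p$ for $\ell\geq\ell_0$,
because $q<p$.
\end{proof}

\section{Growth in Sobolev, H\"older and Gevrey spaces}\label{S:growth}

We now derive Theorems \ref{T:main} and \ref{T:gevrey}. Let $\cX$ be a
Banach space as in Lemma \ref{L:simple}, and let $M_j=2^j$. We measure
the size of shortwave perturbations in $\cX$ by
$$
 b(M)=\int\|v\|_{\cX}\,d\mu_{M,1}(v).
$$

\begin{lemma}\label{L:shy}
Let $K,\e,\delta$ be as in Theorem \ref{T:transfer}, and let
$0<a_j\leq M_j^{-6}$ satisfy $\sum_ja_jb(M_j)<\infty$. Let
$\cE\subset\cX$ be closed. Suppose that, for all sufficiently large $j$,
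every solution with datum in $\cE$ satisfies \eqref{quiet} with $M=M_j$
and $a=a_j$. Then $\cE$ is shy.
\end{lemma}

\begin{proof}
Let $v_j$ be independent random functions with laws $\mu_{M_j,a_j}$. The
series $v=\sum_jv_j$ converges absolutely in $\cX$ almost surely. Let
$f\in\cX$. We condition on all $v_i$ with $i\neq j$, and apply Theorem
\ref{T:transfer} with $\w_*=f+\sum_{i\neq j}v_i$. It shows that the
probability of $f+v\in\cE$ is at most $e^{-n(M_j)}$ for all large $j$,
and hence is zero. The law of $v$ is carried by a closed separable
subspace of $\cX$, so some compact set has positive measure. The
normalized restriction of the law to this set vanishes on all translates
of $\cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We first check that $b(M)\leq C(\eta)M^{k+\eta}$ for every $\eta>0$. For
$\cX=H^k$ this is evident. For $\cX=C^k$ we use the embedding
$\|v\|_{C^k}\leq C\|\Lambda^{k+\eta}v\|_{L^q}$, where
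$q>\max\{2,2/\eta\}$. For each $x$ the functional
$v\mapsto\Lambda^{k+\eta}v(x)$ on $V_M$ has norm at most
$CM^{k+\eta}\sqrt n$. The $q$-th absolute moment of a functional of norm
one over the unit ball of $\R^n$ is at most $C(q)n^{-q/2}$. So the mean
of $\|\Lambda^{k+\eta}v\|_{L^q}^q$ is at most $CM^{(k+\eta)q}$, and the
bound on $b(M)$ follows.

Let $K$ be a positive integer, and let $s,\beta$ be rational numbers with
$0\leq2\beta<3s-\kappa$. In particular, $s>2$. Let $\cE(K,s,\beta)$ be
the set of $\w_0\in\cX$ such that
$$
 \w(t)\in\cM_K\quad\text{and}\quad\|\w(t)\|_{H^s}\leq K(1+t)^\beta
 \quad\text{for all }t\geq0 .
$$
This set is closed, because the solution map is continuous in $C^3$ and
the $H^s$-norm is lower semicontinuous on $C^3$. Choose $\e\in(0,1)$ with
\begin{equation}\label{exponents}
 (3-\e)s-(2-\e)\beta>\kappa+\e ,
\end{equation}
and put $a_j=M_j^{-\kappa-\e}$. Then $a_j\leq M_j^{-6}$ and
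$\sum a_jb(M_j)<\infty$. For data in $\cE(K,s,\beta)$, with
$T=M_j^{2-\e}$ and $N=\delta M_j^{3-\e}$, we have
$$
 \|\n P_{>N}\w(T)\|\leq N^{1-s}K(1+T)^\beta .
$$
By \eqref{exponents} this is at most $Na_j$ for large $j$. So
$\cE(K,s,\beta)$ is shy by Lemma \ref{L:shy}.

Together with Lemma \ref{L:simple}, this shows that a typical $\w_0$ is
simple and belongs to none of the sets $\cE(K,s,\beta)$. For such a
datum Lemma \ref{L:morse} gives part 3) for rational $s$ and $\beta$. The
general case follows by slightly decreasing $s$ and increasing $\beta$.

If $s$ is as in part 1) or part 2), then $s>\kappa/3$. A bound in the
corresponding norm would imply bounds in $C^3$ and in $H^{s'}$ for some
$s'>\kappa/3$. This contradicts part 3) with $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:gevrey}]
Here $b(M)\leq\exp(r(2M)^{1/\sigma})$, and we take
$$
 a_j=M_j^{-6}\exp(-r(2M_j)^{1/\sigma}).
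$$
For a positive integer $K$ and rational $\sigma'\in[1,3\sigma)$, $r'>0$,
consider the closed set of data for which $\w(t)\in\cM_K$ and
$\|\w(t)\|_{G^{\sigma',r'}}\leq K$ for all $t\geq0$. Choose $\e\in(0,1)$
with $(3-\e)/\sigma'>1/\sigma$. For these data, $N=\delta M_j^{3-\e}$ and
large $j$,
$$
 \|\n P_{>N}\w(T)\|\leq KN\exp(-r'N^{1/\sigma'})\leq Na_j .
$$
By Lemma \ref{L:shy} the set is shy. A bound in any $G^{\sigma',r'}$ with
$\sigma'<3\sigma$ implies a bound in $C^3$, and a bound in another such
space with rational parameters. So Lemmas \ref{L:morse} and
\ref{L:simple} complete the proof.
\end{proof}

\section{Twist of the level curves}\label{S:twist}

It remains to prove Proposition \ref{P:twist}. The tangent to a level
curve of the vorticity turns as it is carried by the flow. We show that
its mean rate of turning cannot be the same on all level curves, and
that this rate has no jumps across separatrices. It must then vary
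within some annulus of regular curves.

\subsection{Geometry of the class $\cM_K$}
Let $f\in\cM_K$ and $X=\n^\perp f$. By (M1) and (M3), $f$ has at most $C$
critical points. We list several standard facts, with constants that are
uniform over $\cM_K$.

(G1) At distance at least $r$ from the critical set, $|\n f|\geq c(r)$.
Indeed, if $|\n f(x)|$ is small, then (M1), (M2) and the inverse function
theorem produce a critical point within $C|\n f(x)|$ of $x$.
Consequently, in this region the level sets are graphs in discs of radius
$c(r)$. The part of any level set that lies there has length at most
$C(r)$, and the flow of $X$ traverses it in time at most $C(r)$.

(G2) For each critical point $z$ there is a $C^1$ chart $x=\Phi(y)$,
defined on a square $|y_1|,|y_2|\leq r_0=r_0(K)$, such that $\Phi(0)=z$
and $f\circ\Phi-f(z)$ equals $\pm|y|^2$ or $y_1y_2$. Moreover,
\begin{equation}\label{chart}
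 |D\Phi|+|(D\Phi)^{-1}|\leq C,\qquad |D\Phi(y)-D\Phi(0)|\leq C|y| .
\end{equation}
This comes from the usual proof of the Morse lemma. One writes
$f(z+x)-f(z)=H(x)x\cdot x$ with $\|H\|_{C^1}\leq C$, and reduces $H(x)$
to normal form by a substitution $y=R(x)x$ with
$\|R^{\pm1}\|_{C^1}\leq C$. We take $r_0^2<1/(4K)$. From (G1) and (G2),
\begin{equation}\label{area}
 \operatorname{area}\{|f-h|<\eta\}\leq C\eta|\log\eta|,
 \qquad h\in\R,\ \eta<1/2 .
\end{equation}

(G3) The connected components of the level sets of $f$ form a finite
connected graph, the Reeb graph (see, e.g., \cite{IKM}). Its vertices
correspond to the critical points. Extrema have degree one and saddles
degree three. An edge $e$ is an open annulus filled by regular closed
curves $\cC_{e,h}\subset\{f=h\}$, where $h$ ranges over the open interval
$I_e$ between the critical values at the ends of $e$. The edges ending at
a saddle are those that contain one of the four open quadrants of its
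chart. The edge ending at an extremum contains its punctured chart.

Let $L_e(h)$ be the period of $\cC_{e,h}$ under the flow of $X$. For
$0<\eta<1/(4K)$ let $I_e^\eta$ consist of the points of $I_e$ at distance
at least $\eta$ from its ends. By (G2) and (G3), the curves $\cC_{e,h}$
with $h\in I_e^\eta$ stay at distance at least $c(\eta)$ from the
critical set. So by (G1), on these curves,
\begin{equation}\label{regular}
 |\n f|\geq c(\eta),\qquad c(\eta)\leq L_e(h)\leq C(\eta).
\end{equation}

\subsection{The rate of turning}
Let $u=\n^\perp\Delta^{-1}f$. For a unit vector $\nu$ put
$$
 \gamma(x,\nu)=\nu^\perp\cdot Du(x)\nu .
$$
This function is even in $\nu$, bounded by $C$, and Lipschitz with
constant $C$. At noncritical points we take $\nu=X/|X|$ and write simply
$\gamma(x)$.

The next lemma is the rotation virial of \cite{AS}, with the direction of
the level curves in place of the polar angle of $D\f_t$.

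\begin{lemma}\label{L:virial}
For $f\in\cM_K$ one has
$\displaystyle\int f\gamma\,dx=\int|Du\,\nu|^2dx\geq c$.
\end{lemma}

\begin{proof}
In the basis $(\nu,\nu^\perp)$ the traceless matrix $Du$ has the form
$$
 \begin{pmatrix}\alpha&\gamma-f\\ \gamma&-\alpha\end{pmatrix},
$$
because $\p_1u_2-\p_2u_1=f$. Hence
$\det Du=f\gamma-\alpha^2-\gamma^2=f\gamma-|Du\,\nu|^2$. The integral of
$\det Du$ over the torus vanishes, and the identity follows.

By (M3) there is an extremum $z$ with $|f(z)|\geq1/(2K)$. Then
$|Du(z)|\geq c$. The matrix $Y=DX(z)$ and its inverse are bounded by $C$.
For small $|x|$ we have, at the point $z+x$,
$$
 Du\,\nu=\frac{Du(z)Yx}{|Yx|}+O(|x|).
$$
So the integral of $|Du\,\nu|^2$ over a small disc of radius $r$ about
$z$ is at least $cr^2-Cr^3$. It remains to fix a small $r=r(K)$.
\end{proof}

Let $\bar\gamma_e(h)$ denote the average of $\gamma$ over $\cC_{e,h}$
with respect to the time of the flow of $X$.

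\begin{lemma}\label{L:saddle}
Let $z$ be a saddle of $f\in\cM_K$, let $\nu_1,\nu_2$ be unit vectors
along the two null directions of $D^2f(z)$, and let
$\gamma_z=\frac12(\gamma(z,\nu_1)+\gamma(z,\nu_2))$. If an edge $e$ ends
at $z$, $h\in I_e$, and $\lambda=|h-f(z)|\leq c$, then
$$
 |\bar\gamma_e(h)-\gamma_z|\leq C/|\log\lambda| .
$$
\end{lemma}

\begin{proof}
In the chart (G2) the field $X$ has the form $j(y)(-y_1,y_2)$, where
$j=1/\det D\Phi$. By \eqref{chart}, $c\leq|j|\leq C$ and
$j(y)=j(0)+O(|y|)$. The coordinate axes are tangent at $z$ to $\nu_1$ and
$\nu_2$, say in this order.

The curve $\cC_{e,h}$ crosses the chart along one or two arcs of
hyperbolas $|y_1y_2|=\lambda$. Consider the half of such an arc on which
$|y_1|\geq|y_2|$, and parametrize it by $r=|y_1|\in[\sqrt\lambda,r_0]$.
The element of time is
$$
 \big(|j(0)|^{-1}+O(r)\big)\frac{dr}{r},
$$
and \eqref{chart} gives $\gamma=\gamma(z,\nu_1)+O(r+\lambda r^{-2})$. The
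integral of $r+\lambda r^{-2}$ against $dr/r$ is bounded. So this half
takes time $t_\lambda+O(1)$, where $t_\lambda=|\log\lambda|/(2|j(0)|)$,
and the integral of $\gamma$ over it equals
$t_\lambda\gamma(z,\nu_1)+O(1)$. The same holds for the other half, with
$\nu_2$.

By (M3), the rest of $\cC_{e,h}$ stays at distance at least $c$ from all
critical points. By (G1) it contributes $O(1)$ both to the period and to
the integral of $\gamma$. Dividing the integral by the period, we obtain
the lemma.
\end{proof}

\subsection{Construction of the transported field}

\begin{proof}[Proof of Proposition \ref{P:twist}]
Let $X_t=\n^\perp\w(t)$. The map $\f_t$ conjugates the flow of $X_0$ to
that of $X_t$. It identifies the Reeb graphs of all $\w(t)$, and the
intervals $I_e$ and periods $L_e$ do not depend on $t$. Let
$\bar\gamma_e(h,t)$ be the average defined above for $f=\w(t)$, and put
$$
 \Theta_e(h)=\int_0^T\bar\gamma_e(h,t)\,dt .
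$$
Note that $|\Theta_e|\leq CT$.

{\sc Step 1.} \emph{Angle coordinates.}

Fix $\eta\in(0,1/(4K))$ and an edge $e$, and let $I=I_e^{\eta/2}$. Choose
$h_0\in I$ and a point $x_0$ on the initial curve $\cC_{e,h_0}$. Let
$\zeta_t(h)$ solve
$$
 \frac{d\zeta_t}{dh}=\frac{\n\w}{|\n\w|^2}(t,\zeta_t),\qquad
 \zeta_t(h_0)=\f_t(x_0).
$$
Let $\Psi_t(\theta,h)$ be the image of $\zeta_t(h)$ under the flow of
$X_t$ for time $\theta L_e(h)$. Then $\Psi_t$ maps $(\R/\Z)\times I$
bijectively onto the corresponding closed annulus of $\w(t)$, and depends
continuously on $t$.

The field $X_t$ is bounded in $C^2$. By \eqref{regular} and the implicit
function theorem, the $C^2$-norms of $\zeta_t$, $L_e$ and $\Psi_t$ are at
most $C(\eta)$. From $\n\w\cdot\p_h\Psi_t=1$ and
$\p_\theta\Psi_t=L_eX_t$ we get $|\det D\Psi_t|=L_e$. Hence the
$C^2$-norm of $\Psi_t^{-1}$ is also at most $C(\eta)$.

Since $\f_t$ conjugates the two flows, there is a continuous real
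function $\tau_t(h)$, with $\tau_0=0$, such that
\begin{equation}\label{shear}
 \f_t(\Psi_0(\theta,h))=\Psi_t(\theta+\tau_t(h),h).
\end{equation}
For $|t_2-t_1|\leq1$ the map
$\Psi_{t_2}^{-1}\f_{t_2}\f_{t_1}^{-1}\Psi_{t_1}$ has first and second
derivatives bounded by $C(\eta)$. It is the shift of $\theta$ by
$\tau_{t_2}(h)-\tau_{t_1}(h)$. Summing over unit time steps, and denoting
$\p_h$ by a prime, we obtain
\begin{equation}\label{upper}
 \|\tau_t'\|_{C^1(I)}\leq C(\eta)(1+t),\qquad 0\leq t\leq T .
\end{equation}

The argument of the vector $X_t(\Psi_t(\theta,h))$ has gradient in
$(\theta,h)$ bounded by $C(\eta)$. We write its continuous lift as
$2\pi\iota\theta+\beta_t(\theta,h)$, where $\iota$ is a constant integer,
$|\iota|\leq C(\eta)$, and $\beta_t$ is periodic in $\theta$. Along a
particle path $\frac{d}{dt}X_t=Du\,X_t$, so the argument changes at the
rate $\gamma$. We integrate along the path issuing from
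$\Psi_0(\theta,h)$, use \eqref{shear}, and average over $\theta$. This
gives
$$
 \Theta_e(h)=2\pi\iota\,\tau_T(h)
 +\int_0^1\big(\beta_T(\theta,h)-\beta_0(\theta,h)\big)\,d\theta .
$$
Consequently,
\begin{equation}\label{compare}
 |\Theta_e'(h)|\leq C(\eta)\big(|\tau_T'(h)|+1\big),\qquad h\in I .
\end{equation}

{\sc Step 2.} \emph{A lower bound for the twist.}

In this step the constants $C$ and $c$ do not depend on $\eta$. The area
element on the edge $e$ is $L_e(h)\,d\theta\,dh$. We integrate Lemma
\ref{L:virial} over $[0,T]$ and recall that $\w$ has zero mean. The
result is
\begin{equation}\label{moments}
 \sum_e\int_{I_e}h\,\Theta_e(h)L_e(h)\,dh\geq cT,\qquad
 \sum_e\int_{I_e}h\,L_e(h)\,dh=0 .
\end{equation}
Let
$$
 \mathcal D=\sum_e\int_{I_e^\eta}|\Theta_e'(h)|\,dh .
$$
Suppose two edges share a saddle and $\eta$ is small. By Lemma
\ref{L:saddle}, the values of $\Theta$ at the ends of their intervals
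$I_e^\eta$ next to this saddle differ by at most $CT/|\log\eta|$. By
(G3), any two edges are joined by a chain of at most $C$ distinct edges
in which neighbors share a saddle. So there is a number $\Theta^*$,
$|\Theta^*|\leq CT$, such that
$$
 |\Theta_e(h)-\Theta^*|\leq\mathcal D+CT/|\log\eta|
 \quad\text{for all $e$ and all }h\in I_e^\eta .
$$
By the second relation in \eqref{moments}, we may subtract $\Theta^*$
from $\Theta_e$ in the first. The curves with $h\notin I_e^\eta$ fill an
area at most $C\eta|\log\eta|$, by \eqref{area}. Therefore
$$
 cT\leq C\mathcal D+CT/|\log\eta|+CT\eta|\log\eta| .
$$
We now fix $\eta=\eta(K)$ so small that the last two terms add up to at
most $cT/2$. Then $\mathcal D\geq c(K)T$. In view of \eqref{compare}, for
$T\geq T_0(K)\geq1$ there is an edge $e$ on which
\begin{equation}\label{lower}
 \int_{I_e^\eta}|\tau_T'(h)|\,dh\geq c(K)T .
\end{equation}

{\sc Step 3.} \emph{Proof of \eqref{field}.}

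For this edge take a cut-off $\chi(h)$ that equals $1$ on $I_e^\eta$, is
supported in the interior of $I_e^{\eta/2}$, and has $C^1$-norm at most
$C$. We define $F_t$ in the coordinates $\Psi_t$ by
$$
 F_t=\frac{\chi(h)}{T}
 \Big(\p_h+\big(\tau_t'(h)-\tau_T'(h)\big)\,\p_\theta\Big),
$$
and extend it by zero to $\T^2$. The map
$(\theta,h)\mapsto(\theta+\tau_t(h),h)$ preserves $\p_\theta$ and takes
$\p_h$ to $\p_h+\tau_t'\,\p_\theta$. So by \eqref{shear} the family $F_t$
is transported.

The bound $\|F_t\|_{C^1}\leq C$ follows from \eqref{upper} and the
$C^2$-bounds on $\Psi_t^{\pm1}$. At the final time
$F_T=T^{-1}\chi\,\p_h$, so $|F_T|\leq C/T$. At the initial time
$|F_0|\geq c|\tau_T'(h)|/T$ for $h\in I_e^\eta$. Hence $\|F_0\|\geq c$ by
\eqref{regular}, \eqref{lower} and the Cauchy--Schwarz inequality.
\end{proof}

With this proposition, the proofs of Theorems \ref{T:transfer},
\ref{T:main} and \ref{T:gevrey} are complete.

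\end{document}
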